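\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{The fine structure of zeros for the Cantor measure and other singular measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the zeros of the orthogonal polynomials for the Cantor measure have limiting local statistics. After unfolding by the equilibrium measure, they converge to a stationary point process which is neither clock nor Poisson. The rescaled Christoffel--Darboux kernel also converges in distribution. Both limits are unchanged if the measure is multiplied by a positive continuous function. More generally, for every doubling measure on a uniformly perfect subset of $\R$, we find the exact order of the Christoffel function at every point and of every unfolded zero spacing, and we identify the kernels that replace the sine kernel.
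\end{abstract}

\section{Introduction}

Let $\mu$ be a finite measure on $\R$ whose support $E$ is compact and of positive capacity. Let $\{p_n\}_{n=0}^\infty$ be its orthonormal polynomials, let $x_{1,n}<\dots<x_{n,n}$ be the zeros of $p_n$, and let
\[
K_n(x,y)=\sum_{j=0}^{n-1}p_j(x)p_j(y)
\]
be the Christoffel--Darboux (CD) kernel. We write $\omega$ for the equilibrium measure of $E$ and $g$ for the Green function of $\C\setminus E$ with pole at infinity. For regular measures, $\omega$ gives the global distribution of the zeros. Their local distribution is governed by scaling limits of $K_n$, as are the local eigenvalue statistics of the unitary ensemble associated with $\mu$. The model result is the universality limit
\begin{equation}\label{sine}
\lim_{n\to\infty}\frac{K_n(x+\frac an,x+\frac bn)}{K_n(x,x)}=\frac{\sin(\pi\omega'(x)(b-a))}{\pi\omega'(x)(b-a)},
\end{equation}
which implies that the zeros near $x$ are asymptotically equally spaced (clock behavior).

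Sine kernel limits are now well understood. For measures with an absolutely continuous part, see \cite{Lub,ALS,ELS}. Breuer \cite{Br} found the first singular measures satisfying \eqref{sine}. Eichinger, Luki\'c and Woracek \cite{ELW} characterized sine kernel limits with regularly varying scaling in terms of tangent measures, and showed that such limits force the measure to be one-dimensional. The familiar singular measures, beginning with the Cantor measure, therefore lie outside this theory.

The fine structure of the zeros for such measures is an open problem popularized by Simon; see the discussion in \cite{EKLY}. Last and Simon \cite{LS} bounded spacings in terms of transfer matrices. Kr\"uger and Simon \cite{KS} proved polynomial bounds on the transfer matrices of the Cantor measure and studied its polynomials numerically. The closest work is that of Eichinger, Kheifets, Luki\'c and Yuditskii \cite{EKLY}, who found new families of limit kernels at points of self-similarity of fractal measures. As far as we know, the order of the spacings near a typical point of the Cantor set has not been determined, nor has the existence of a limit law.

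We settle both questions. Let $\cC$ be the middle-third Cantor set and $\mu_\cC$ the Cantor measure. For $x\in\cC$, let $I_k(x)$ be the piece of $\cC$ of generation $k$ (and diameter $3^{-k}$) containing $x$. With $\omega$ the equilibrium measure of $\cC$, put
\[
k_n(x)=\max\{k:\omega(I_k(x))\ge 1/n\},\qquad \cN(y)=\omega((-\infty,y]).
\]

\begin{theorem}\label{cantor}
Let $d\mu=w\,d\mu_\cC$, where $w$ is positive and continuous on $\cC$. Let $x$ be a random point with law $\omega$, and let $k=k_n(x)$. As $n\to\infty$:
\begin{enumerate}
\item[(i)] The kernels $w(x)2^{-k}K_n(x+3^{-k}a,x+3^{-k}b)$ converge in distribution, in the topology of locally uniform convergence on $\C^2$.
\item[(ii)] The unfolded zeros
\[
\xi_n=\sum_{j=1}^n\delta_{\,n(\cN(x_{j,n})-\cN(x))}
\]
converge in distribution to a stationary point process $\xi$. If $n'/n\to1$, then $(\xi_n,\xi_{n'})$ converges in distribution to $(\xi,\xi)$.
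\end{enumerate}
Neither limit depends on $w$, and $\xi$ is not a random translate of a fixed lattice.
\end{theorem}

\begin{remark*}
No averaging over $n$ is involved. The case $n'=n+1$ of (ii) says that typical unfolded zeros of $p_n$ and $p_{n+1}$ asymptotically coincide. For a smooth weight on an interval they are separated by a definite fraction of a spacing. Both limits are constructed in Section 5, but we have no closed formula for them.
\end{remark*}

The proof rests on two general results. Write $B(x,r)=(x-r,x+r)$. The set $E$ is \emph{uniformly perfect} if, for some $\theta\in(0,1)$, it meets $B(x,r)\setminus B(x,\theta r)$ whenever $x\in E$ and $0<r\le\operatorname{diam}E$. The measure $\mu$ is \emph{doubling} if $\mu(B(x,2r))\le C\mu(B(x,r))$ for all $x\in E$ and $r>0$. Both conditions hold for doubling measures on an interval and for self-similar measures with disjoint pieces. For $x\in E$, let $\Delta_n(x)$ be the least $r$ with $\omega(B(x,r))=1/n$.

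\begin{theorem}\label{bounds}
Let $\mu$ be doubling, with uniformly perfect support $E$. Then, uniformly in $n$, $x\in E$ and $1\le j<n$,
\[
K_n(x,x)\asymp\frac1{\mu(B(x,\Delta_n(x)))},\qquad \omega([x_{j,n},x_{j+1,n}])\asymp\frac1n .
\]
\end{theorem}

When $E$ is an interval, this is due to Mastroianni and Totik \cite{MT1,MT2}. For the Cantor measure it gives $K_n(x,x)\asymp2^{k_n(x)}$ at every point of $\cC$.

\begin{corollary}
For $\mu$ as in Theorem \ref{cantor}, the empirical distribution of the spacings $s_{j,n}=n\,\omega([x_{j,n},x_{j+1,n}])$ converges weakly. The limit is independent of $w$, has compact support in $(0,\infty)$, and is not a point mass.
\end{corollary}

\begin{proof}
By Theorem \ref{bounds}, the $s_{j,n}$ lie in a compact subset of $(0,\infty)$. Let $\ell_n$ be the length of the gap of $\xi_n$ containing $0$. Since $\cN(x)$ is uniform on $[0,1]$, we have $\frac1n\sum_jf(s_{j,n})=\mathbb E[f(\ell_n)/\ell_n]$ for $f\in C_c(0,\infty)$. This converges by Theorem \ref{cantor}, because a stationary process almost surely has no point at $0$. If the limit were a point mass, $\xi$ would be a random translate of a fixed lattice.
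\end{proof}

We now describe the limit kernels. Let $\mu$ be as in Theorem \ref{bounds}. Suppose that $x_k\in E$, $r_k\to0$, $c_k>0$, and
\begin{equation}\label{blow}
\mu_k:=c_k\,\mu(x_k+r_k\,\cdot\,)\to\nu\ne0\quad\text{vaguely}.
\end{equation}
Let $F$ be the support of $\nu$. It has a \emph{Martin function} $M$: the unique continuous $M\ge0$ on $\C$ that vanishes on $F$, is harmonic off $F$, and satisfies $M(\bar z)=M(z)$ and $M(i)=1$. Uniqueness is a theorem of Ancona and Benedicks \cite{An1,Ben}. For $\tau>0$, let $\cH_\tau$ be the space of entire functions $f\in L^2(\nu)$ such that, for some $C_f$,
\[
|f(z)|\le C_f(1+|z|)^{C_f}e^{\tau M(z)}.
\]
Call $\tau$ \emph{exceptional} if $\bigcup_{\tau'<\tau}\cH_{\tau'}$ is not dense in $\cH_\tau$.

\begin{theorem}\label{kernels}
The space $\cH_\tau$ is closed in $L^2(\nu)$ and has a reproducing kernel, which we write as $\cK_\tau(a,\bar b)$. At most countably many $\tau$ are exceptional. If $n_kg(x_k+ir_k)\to\tau$ and $\tau$ is not exceptional, then
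\[
c_k^{-1}K_{n_k}(x_k+r_ka,x_k+r_kb)\to\cK_\tau(a,b)
\]
locally uniformly on $\C^2$.
\end{theorem}

If $\nu$ is Lebesgue measure, then $M(z)=|\Im z|$, the space $\cH_\tau$ is the Paley--Wiener space, and $\cK_\tau$ is the sine kernel. Describing limits through spaces of entire functions goes back to \cite{Lub2}, and the role of tangent measures to \cite{ELW}. Theorem \ref{kernels} allows the tangent measure to be non-unique, and it says which space corresponds to a given degree.

The idea of the proof of Theorem \ref{cantor} is as follows. By Theorem \ref{kernels}, the kernel near $x$ depends only on the magnified Cantor set and on the number $n\omega(I_k(x))$. A renewal theorem shows that these data have a limit law. However, the kernel determines the zeros only up to one parameter, a boundary condition. The main step is to show that this parameter can be chosen in only one way compatible with translations. A second choice would make certain transfer matrices asymptotically triangular, which contradicts their growth in the gaps of $\cC$.

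Section 2 contains preliminary estimates. Theorems \ref{bounds}, \ref{kernels} and \ref{cantor} are proved in Sections 3, 4 and 5, respectively.

\section{Preliminaries}

From now on $\mu$ is doubling, $E$ is uniformly perfect, and $\operatorname{diam}E=1$. The letters $C,c$ denote positive constants, $D(x,r)$ is a disc, and $G(x,r)=g(x+ir)$. We use freely the Bernstein--Walsh inequality $|P(z)|\le e^{g(z)\deg P}\max_E|P|$.

Suppose that $u\ge0$ is harmonic in $\C_+$, symmetric about $\R$, and nondecreasing in $|\Im z|$. The Green function of a real compact set is an example. Harnack's inequality gives
\begin{equation}\label{har}
u(z)\le C(1+|z-x|/r)\,u(x+ir),\qquad x\in\R,\ r>0,\ z\in\C.
\end{equation}

Uniformly perfect sets satisfy a capacity density condition \cite{Pom}. They are therefore regular, and there is $\gamma\in(0,1]$ with the following property \cite{An2}. Let $t\in E$ and $r\le2$, and let $u\ge0$ be continuous on $\overline{D(t,r)}$, zero on $E$ and harmonic off $E$. Then
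\begin{equation}\label{hol}
u(z)\le C(|z-t|/r)^\gamma\max_{\overline{D(t,r)}}u,\qquad z\in D(t,r).
\end{equation}
Consequently, for $x\in E$ and $0<r\le R\le2$,
\begin{equation}\label{green}
\frac rR\,G(x,R)\le G(x,r)\le C\Big(\frac rR\Big)^\gamma G(x,R),\qquad \omega(B(x,r))\asymp G(x,r).
\end{equation}
To see the last relation, let $J(r)$ be the mean of $g$ over $|z-x|=r$. Then $J(r)=\int_0^r\omega(B(x,s))\,ds/s$, and $J(r)\asymp G(x,r)$ by \eqref{har} and Harnack's inequality. The upper bound follows by considering $J(2r)$, and the lower bound by considering $J(r)-J(cr)$ with $c$ small.

After decreasing $\gamma$, doubling and uniform perfectness also give, for the same $x,r,R$,
\begin{equation}\label{dbl}
c(r/R)^C\le\frac{\mu(B(x,r))}{\mu(B(x,R))}\le C(r/R)^\gamma .
\end{equation}
Put $m_n(x)=\mu(B(x,\Delta_n(x)))$. We claim that
\begin{equation}\label{temp}
m_n(t)\ge c\Lambda^{-C}m_n(x),\qquad x,t\in E,\quad \Lambda=1+|t-x|/\Delta_n(x).
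\end{equation}
Indeed, $R=\Lambda\Delta_n(x)$ satisfies $G(t,R)\le C\Lambda/n$ by \eqref{har}. Hence $\Delta_n(t)\ge c\Lambda^{-1/\gamma}R$ by \eqref{green}, and \eqref{dbl} applies.

Our first lemma supplies fast decreasing polynomials on $E$. The method, discretization of a logarithmic potential, is classical; see \cite{ST}, and \cite{And} for Chebyshev polynomials on uniformly perfect sets.

\begin{lemma}\label{fast}
Let $x$ lie in the convex hull of $E$, let $r>0$, and suppose that $\dist(x,E)\le Lr$. There is a polynomial $q$ with only real zeros such that
\[
q(x)=1,\qquad \deg q\le \frac{C_L}{G(x,r)},\qquad |q(t)|\le\frac{C_0}{1+|t-x|/r}\quad(t\in E).
\]
Here $C_0$ is independent of $L$, and $q=1$ if $r>1/8$.
\end{lemma}

\begin{proof}
Assume $r\le1/8$. For each $j\ge0$ with $r_j=2^jr\le1/4$, let $g_j$ be the Green function of the complement of $E\setminus B(x,r_j)$, and put $h_j=g_j/g_j(x)$. The function $g_j\ge g$ is harmonic in $D(x,r_j)$, so
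\[
g_j(x)\ge cG(x,r_j)\ge c_L2^{\gamma j}G(x,r).
\]
Let $u=A\sum_jh_j$, where the constant $A$ will be chosen below. Its Riesz measure $\lambda$ has no atoms, is supported on $E\setminus B(x,r)$, and has mass at most $C_LA/G(x,r)$.

Let $q$ have a zero at each point where the distribution function of $\lambda$ first reaches a positive integer, and normalize by $q(x)=1$. Let $d(s)\in[0,1)$ be the fractional part of this distribution function. Integration by parts gives, for $z\in\C_+$,
\begin{equation}\label{disc}
\big|\nabla(u-\log|q|)(z)\big|=\Big|\int\frac{d(s)-d(x)}{(z-s)^2}\,ds\Big|\le\int_{|s-x|\ge r}\frac{ds}{|z-s|^2}.
\end{equation}
This is at most $\pi/\Im z$, and at most $2/r$ when $\Re z=x$.

Let $t\in E$ with $R=|t-x|\ge2r$. Put $\Lambda=R/r$ and $z=t+\frac i2R\Lambda^{-1/\gamma}$. By \eqref{har}, $h_j(\zeta)\le C(1+|\zeta-x|/r_j)$ on $\C$. If $r_j\le R/4$, then \eqref{hol} in $D(t,R/2)$ gives $h_j(z)\le C2^{-j}$. If $r_j\ge4R$, then Harnack's inequality gives $h_j(z)\le1+CR/r_j$. For the at most four remaining $j$, we have $h_j(z)\le C$. Hence
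\[
u(z)-u(x)\le A(C-\log\Lambda).
\]
Now integrate \eqref{disc} along the polygon with vertices $x$, $x+iR$, $t+iR$, $z$. Since the zeros of $q$ are real,
\[
\log|q(t)|\le\log|q(z)|\le A(C-\log\Lambda)+C+C\log\Lambda,
\]
with $C$ independent of $A$ and $L$. Take $A=C+1$. For $|t-x|<2r$, the same argument with $z=t+ir$ gives $|q(t)|\le C$.
\end{proof}

When $x\in E$, this polynomial is bounded by a constant on $D(x,r)$, by Bernstein--Walsh and \eqref{har}. Therefore
\begin{equation}\label{near}
|q(z)-1|\le C|z-x|/r,\qquad z\in D(x,r).
\end{equation}

\begin{lemma}\label{nik}
Let $x\in E$. If $\deg P\le2n$ and $p\in\{1,2\}$, then
\begin{equation}\label{nik1}
|P(x)|^pm_n(x)\le C\int|P|^p\,d\mu .
\end{equation}
If $\deg P\le n$ and $z\in\C$, then
\begin{equation}\label{nik2}
|P(z)|^2m_n(x)\le C\Big(1+\frac{|z-x|}{\Delta_n(x)}\Big)^Ce^{2ng(z)}\int|P|^2\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
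It suffices to prove \eqref{nik1} at a point $x$ where $|P|^pm_n$ is at least half its supremum over $E$. Take $q$ from Lemma \ref{fast} with $r=\Delta_n(x)$. By \eqref{temp}, for a fixed large $N$ we have $|Pq^N|\le C|P(x)|$ on $E$. Since $\deg(Pq^N)\le Cn$, a bound of the same form holds on $D(x,r)$. Cauchy's estimate then gives $|Pq^N|\ge|P(x)|/2$ on $B(x,cr)$. Thus $|P|\ge c|P(x)|$ there, and \eqref{nik1} follows from \eqref{dbl}.

For \eqref{nik2}, take $r=\Delta_n(x)+C|z-x|$, with $C$ so large that $|q(z)|\ge1/2$ by \eqref{near}. By \eqref{nik1} and \eqref{temp},
\[
\max_E|Pq^N|\le C(r/\Delta_n(x))^Nm_n(x)^{-1/2}\|P\|_{L^2(\mu)}.
\]
Apply Bernstein--Walsh at $z$, noting that $g(z)\deg q\le C$.
\end{proof}

\begin{lemma}\label{gap}
Let $a$ lie in a bounded gap of $E$, and let $d=\dist(a,E)$. For all $n,\ell\ge1$ and all $z$ with $\Re z=a$,
\[
K_{n+\ell}(z,\bar z)\ge\tfrac14e^{c\ell G(a,d)}K_n(z,\bar z).
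\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{fast} at $a$ with $r=d/(2C_0)$. Then $|q|\le1/2$ on $E$, $|q(z)|\ge1$, and $\deg q\le C/G(a,d)$. Recall that $K_n(z,\bar z)$ is the maximum of $|P(z)|^2/\|P\|^2_{L^2(\mu)}$ over $\deg P<n$. Multiply the extremal $P$ by $q^{\lfloor\ell/\deg q\rfloor}$.
\end{proof}

We also need some facts about transfer matrices. Let $a_n,b_n$ be the Jacobi parameters of $\mu$. For a column vector $u\in\C^2$, put $[u]=\Im(u_1\bar u_2)$, and let $u_*=(i,1)^{\mathsf T}$. A \emph{frame} for a kernel $K$ is a pair $v=(A,B)^{\mathsf T}$ of entire functions, real on $\R$, with
\[
(z-\zeta)K(z,\zeta)=A(z)B(\zeta)-B(z)A(\zeta).
\]
In particular $[v(z)]=K(z,\bar z)\Im z$. By the CD formula, $(a_np_n,p_{n-1})^{\mathsf T}$ is a frame for $K_n$, and so is its image under any element of $SL_2(\R)$. Exactly one of these satisfies $v(i)=K(i,-i)^{1/2}u_*$, and we call it the \emph{standard frame}. It is given by
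\[
A(z)\mp iB(z)=\frac{(z\mp i)K(z,\pm i)}{K(i,-i)^{1/2}},
\]
so it depends continuously on the kernel. Thus a locally uniform limit of CD kernels with $K(0,0)>0$ also has a standard frame. By Hurwitz's theorem, $B$ has no zeros in $\C_+$ and $A/B$ maps $\C_+$ into itself.

The recursion takes $(a_np_n,p_{n-1})^{\mathsf T}$ to $(a_{n+1}p_{n+1},p_n)^{\mathsf T}$ by the matrix
\[
T(z)=\begin{pmatrix}(z-b_{n+1})/a_n&-a_n\\ 1/a_n&0\end{pmatrix},
\]
which satisfies
\begin{equation}\label{expand}
\det T=1,\qquad [T(z)u]\ge[u]\quad(u\in\C^2,\ \Im z\ge0).
\end{equation}
Let $\cT$ be the set of locally uniform limits of real polynomial matrices satisfying \eqref{expand}. It contains $SL_2(\R)$ and is closed under products and under increasing real affine changes of variable.

\begin{lemma}\label{normal}
If $T\in\cT$, then $\|T(z)\|\le C\|T(i)u_*\|^{C(1+|z|)}$ for all $z\in\C$.
\end{lemma}

\begin{proof}
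We may assume that $T$ is a polynomial and that $\Im z\ge0$. In the basis $u_*,\bar u_*$, the form $[\,\cdot\,]$ becomes $|u_1|^2-|u_2|^2$. Let $t_{jl}$ be the entries of $T$ in this basis. Applying \eqref{expand} to the vectors $(1,\zeta)^{\mathsf T}$ with $|\zeta|<1$ gives $|t_{11}|\ge\max(1,|t_{12}|,|t_{21}|)$. Since $\det T=1$, also $|t_{22}|\le2|t_{11}|$. The zeros of $t_{11}$ lie in the lower half-plane, so \eqref{har} applies to the symmetric extension of $\log|t_{11}|$.
\end{proof}

\section{Proof of Theorem \ref{bounds}}

\begin{proof}[Proof of Theorem \ref{bounds}]
We may assume $n\ge2$. The bound $K_n(x,x)\le C/m_n(x)$ follows from \eqref{nik1}.

For the opposite bound, fix a large $N$ and take $q$ from Lemma \ref{fast} with $r=C_1\Delta_n(x)$. If $C_1$ is large, then $P=q^N$ has degree at most $n/4$ by \eqref{green}, and so at most $n-2$. By \eqref{dbl},
\[
\int\Big(1+\frac{(t-x)^2}{r^2}\Big)P(t)^2\,d\mu(t)\le Cm_n(x).
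\]
Since $P(x)=1$, this gives $K_n(x,x)\ge c/m_n(x)$.

Together with \eqref{nik1}, it also gives $\int(t-x)^2P^2\,d\mu\le Cr^2\int P^2\,d\mu$. Gaussian quadrature at the zeros of $p_n$ is exact for both integrals. Hence $p_n$ has a zero in $B(x,C\Delta_n(x))$ for every $x\in E$.

Now let $I=(x_{j,n},x_{j+1,n})$. Choose $x\in E$ dividing $I$ into two parts of equal $\omega$-measure. One of the parts lies in $B(x,C\Delta_n(x))$, so $\omega(I)\le C/n$.

For the lower bound, consider
\[
S(t)=\frac{p_n(t)^2}{(t-x_{j,n})(t-x_{j+1,n})}.
\]
This polynomial has $\mu$-integral zero, is nonpositive on $I$, and is nonnegative elsewhere. Thus $\int_I|S|\,d\mu=\frac12\int|S|\,d\mu$, and \eqref{nik1} with $p=1$ gives $\int_Id\mu/m_n\ge c$. Split $I$ at its midpoint. By symmetry we may assume that the left half $I'$ satisfies
\begin{equation}\label{half}
\int_{I'}\frac{d\mu}{m_n}\ge\frac c2 .
\end{equation}
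Let $x=\max(E\cap\overline{I'})$ and $r=x-x_{j,n}$, so that $B(x,r)\subset I$. If $\omega(I)\le\kappa/n$ with $\kappa$ small, then \eqref{green} gives $r\le C\kappa\Delta_n(x)$. By \eqref{temp} and \eqref{dbl},
\[
\int_{I'}\frac{d\mu}{m_n}\le\frac{C\mu(B(x,2r))}{m_n(x)}\le C\kappa^\gamma .
\]
For small $\kappa$ this contradicts \eqref{half}.
\end{proof}

\section{Proof of Theorem \ref{kernels}}

\begin{proof}[Proof of Theorem \ref{kernels}]
By doubling, $\mu_k(B(0,1))$ is bounded above and below, and the supports $E_k$ of $\mu_k$ converge to $F$. Put
\[
g_k(z)=\frac{g(x_k+r_kz)}{G(x_k,r_k)}.
\]
These functions are locally bounded and equicontinuous, by \eqref{har} and \eqref{hol}. Every limit has the properties defining $M$. Thus $g_k\to M$ locally uniformly. By \eqref{green}, $M(iL)\to\infty$ as $L\to\infty$.

Suppose that $n_kG(x_k,r_k)\to\tau\in(0,\infty)$, so that $\Delta_{n_k}(x_k)\asymp r_k$. The rescaled kernel in the theorem is the $n_k$-th CD kernel of $\mu_k$. Denote it by $K^{(k)}$.

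\emph{Step 1: limits of polynomials.} Let $\deg P_k<n_k$ and $\|P_k\|_{L^2(\mu_k)}\le1$. By \eqref{nik2}, a subsequence converges locally uniformly to an entire function $f$ with
\begin{equation}\label{lim}
\|f\|_{L^2(\nu)}\le1,\qquad |f(z)|\le C(1+|z|)^Ce^{\tau M(z)}.
\end{equation}
The constant is locally uniform in $\tau$.

\emph{Step 2: approximation by polynomials.} Let $f\in\cH_{\tau'}$ with $\tau'<\tau$. We claim that for every $z_0\in\C$,
\begin{equation}\label{low}
|f(z_0)|^2\le\|f\|_{L^2(\nu)}^2\,\liminf_kK^{(k)}(z_0,\bar z_0).
\end{equation}
We use the $\bar\partial$ method familiar from the theory of Bergman kernels. Choose $R_k\to\infty$ so slowly that $|g_k-M|\le1$ on $D(0,2R_k)$. Let $\chi_k$ be a smooth cutoff, equal to $1$ on $D(0,R_k)$ and supported in $D(0,2R_k)$, with uniformly bounded gradient. Put
\[
\phi_k=2\tau'g_k+(C_f+2)\log(1+|z|^2).
\]
This function is subharmonic. By H\"ormander's theorem \cite[Theorem 4.4.2]{Hor}, there is $u_k$ with $\bar\partial u_k=f\bar\partial\chi_k$ and
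\[
\int_\C\frac{|u_k|^2e^{-\phi_k}}{(1+|z|^2)^2}\le\int_\C|f\bar\partial\chi_k|^2e^{-\phi_k}\le C\int_{|z|>R_k}\frac1{(1+|z|^2)^2}\to0 .
\]
Thus $P_k=\chi_kf-u_k$ is entire, $P_k\to f$ locally uniformly, and
\[
\int_\C\frac{|P_k|^2e^{-\phi_k}}{(1+|z|^2)^2}\le C .
\]
It follows that $P_k$ is a polynomial of degree at most $\tau'/G(x_k,r_k)+C$. For $t\in E_k$, \eqref{har} and \eqref{hol} give $g_k\le C$ on $D(t,(1+|t|)^{-1/\gamma})$. The submean inequality on this disc yields $|P_k(t)|\le C(1+|t|)^C$ on $E_k$.

Pass to a subsequence realizing the lower limit in \eqref{low}. Let $q_{k,L}$ be the polynomial of Lemma \ref{fast} for $x=x_k$ and $r=Lr_k$, written in the rescaled variable. Along a further subsequence it converges to an entire function $Q_L$, with $|Q_L|\le C_0$ on $F$. By \eqref{near}, $Q_L\to1$ locally uniformly as $L\to\infty$.

Fix $N$ so large that, for each $L$, the integrals $\int|P_kq_{k,L}^N|^2\,d\mu_k$ have uniformly small tails. This is possible by \eqref{dbl}. These integrals then converge to $\int|fQ_L^N|^2\,d\nu$. Moreover,
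\[
\deg(P_kq_{k,L}^N)\le\frac{\tau'+CN/M(iL)+o(1)}{G(x_k,r_k)}<n_k
\]
once $L$ and then $k$ are large. This proves \eqref{low} for $fQ_L^N$. Letting $L\to\infty$ proves it for $f$.

\emph{Step 3: conclusion.} Apply Steps 1 and 2 to degrees with $n_kG(x_k,r_k)\to\tau''>\tau$, and let $\tau''\downarrow\tau$. We find that every $f$ in the unit ball of $\cH_\tau$ satisfies \eqref{lim}. Hence $\cH_\tau$ is complete and has a reproducing kernel, and $\cH_\tau=\bigcap_{\tau''>\tau}\cH_{\tau''}$. The two steps now say that
\begin{equation}\label{sand}
\sup_{\tau'<\tau}\cK_{\tau'}(z,\bar z)\le\liminf_kK^{(k)}(z,\bar z)\le\limsup_kK^{(k)}(z,\bar z)\le\cK_\tau(z,\bar z).
\end{equation}
If $\tau$ is not exceptional, the two ends agree. The kernels $K^{(k)}$ form a normal family on $\C^2$, and an entire function on $\C^2$ is determined by its values at the points $(z,\bar z)$. So $K^{(k)}\to\cK_\tau$.

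Finally, the spaces $\cH_\tau\ominus\overline{\bigcup_{\tau'<\tau}\cH_{\tau'}}$ are mutually orthogonal in the separable space $L^2(\nu)$. At most countably many of them are nonzero.
\end{proof}

\section{Proof of Theorem \ref{cantor}}

We first parametrize the magnifications of $\cC$, as in the scenery process of \cite{BF}. Let $\Sigma=\{0,2\}^\Z$, with the shift $(\sigma\eps)_j=\eps_{j+1}$. For $\eps\in\Sigma$ and $k\in\Z$, put
\[
\cC_k(\eps)=3^{-k}\cC-\sum_{j>k}\eps_j3^{-j},\qquad F_\eps=\bigcup_k\cC_k(\eps).
\]
The sets $\cC_k(\eps)$ contain $0$ and decrease with $k$. Let $\nu_\eps$ be the measure on $F_\eps$ whose restriction to $\cC_k(\eps)$ is the Cantor measure of mass $2^{-k}$. Let $M_\eps$ be the multiple of the Martin function of $F_\eps$ whose Riesz measure $\omega_\eps$ gives $\cC_0(\eps)$ mass one.

An \emph{environment} is a pair $\eta=(\eps,s)\in\Sigma\times\R$. Put $M_\eta=e^sM_\eps$, $\omega_\eta=e^s\omega_\eps$, and $\eta^h=(\eps,s+h)$. Let $\cK_\eta$ be the kernel of Theorem \ref{kernels} for $\nu=\nu_\eps$ and $\tau M=M_\eta$. Call $\eta$ exceptional if this $\tau$ is. By \eqref{sand} and right continuity in $\tau$, the map $\eta\mapsto\cK_\eta$ and the set of exceptional $\eta$ are Borel.

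For $x\in\cC$, let $\eps(x)$ be its sequence of ternary digits, with $\eps_j=0$ for $j\le0$. Suppose that $k\to\infty$ and that $x$ and $n$ vary so that
\[
\big(\sigma^k\eps(x),\ \log(n\omega(I_k(x)))\big)\to\eta=(\eps,s).
\]
Every environment arises in this way. Then \eqref{blow} holds with $r_k=3^{-k}$, $c_k=2^k/w(x)$ and $\nu=\nu_\eps$. By Section 4,
\begin{equation}\label{conv}
\begin{gathered}
ng(x+3^{-k}\,\cdot\,)\to M_\eta,\qquad n\omega(x+3^{-k}\,\cdot\,)\to\omega_\eta,\\
w(x)2^{-k}K_n(x+3^{-k}a,x+3^{-k}b)\to\cK_\eta(a,b),
\end{gathered}
\end{equation}
the last provided that $\eta$ is not exceptional. Thus $M_\eta$ and $\omega_\eta$ satisfy \eqref{green} at all scales and, by a diagonal argument, depend continuously on $\eta$.

The function $\rho(\eps)=-\log\omega_\eps(\cC_1(\eps))$ is therefore continuous and positive. Magnification by $3$ changes $(\eps,s)$ to $(\sigma\eps,s-\rho(\eps))$, and a fundamental domain for this map is
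\[
\cX=\{(\eps,s):0\le s<\rho(\eps)\}.
\]
Let $\eta_n(x)=\big(\sigma^k\eps(x),\log(n\omega(I_k(x)))\big)$ with $k=k_n(x)$.

\begin{lemma}\label{renew}
There is a finite shift-invariant measure $\Pi$ on $\Sigma$ such that, if $x$ has law $\omega$, then $\eta_n(x)$ converges in distribution to $\PP=(\Pi\otimes ds)|_\cX$. For $\PP$-a.e.\ $\eta$, the measure $\omega_\eta$ has infinite mass on both half-lines.
\end{lemma}

\begin{proof}
We also write $\sigma$ for the digit shift on $\cC$. By Carleson \cite{Car} and Makarov--Volberg \cite{MV}, there is a H\"older continuous function $\varphi$ on $\cC$ such that
\begin{equation}\label{gibbs}
\int f\,d\omega=\int\sum_{\sigma y=x}e^{-\varphi(y)}f(y)\,d\omega(x),\qquad f\in C(\cC).
\end{equation}
Put $S_k\varphi=\sum_{j<k}\varphi\circ\sigma^j$. Then $\omega(I_k(x))\asymp e^{-S_k\varphi(x)}$. So $-\varphi$ has pressure zero, and $S_k\varphi>0$ for large $k$.

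Lalley's renewal theorem \cite[Theorem 1]{Lal} applies to such a function, provided it is not cohomologous to one with values in a discrete subgroup of $\R$. It gives a positive continuous function $H$ with
\begin{equation}\label{lal}
\#\{(k,y):\sigma^ky=x,\ S_k\varphi(y)\le a\}\sim H(x)e^a,\qquad a\to\infty,
\end{equation}
uniformly in $x$.

We verify the proviso by a harmonic continuation argument of the kind used in \cite{MV}. Suppose that $\varphi=\varphi_0+\chi\circ\sigma-\chi$, where $\chi$ is continuous and $\varphi_0$ has discrete range. Then $\varphi_0$ depends only on the first $m$ digits, for some $m$. Fix a piece $I$ of generation $m$. Pull $\omega$ back to $I$ by any inverse branch of $\sigma^k$. By \eqref{gibbs}, the result is a constant multiple of $(1+o(1))e^{-\chi}\omega|_I$ as $k\to\infty$.

Apply this to the branches fixing $0$ and $1$. It shows that the Martin functions $M^0$ of $F^0=\bigcup_k3^k\cC$ and $M^1$ of $1-F^0$ have proportional Riesz measures on $I$. So, for some $c>0$, the function $M^0-cM^1$ is harmonic near the convex hull of $I$. It vanishes on $I$, hence on a real interval. By symmetry its normal derivative vanishes there too. Therefore $M^0=cM^1$, which is false because these functions have different zero sets. This proves \eqref{lal}.

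By \eqref{gibbs} and \eqref{lal}, for $\Phi\in C_c(\cC\times\R)$,
\begin{equation}\label{key}
\sum_{k\ge0}\int\Phi\big(\sigma^kx,\log n-S_k\varphi(x)\big)\,d\omega(x)\to\iint\Phi(x,s)H(x)\,d\omega(x)\,ds .
\end{equation}
Let $\Omega_n$ be the sum over $k\ge0$ of the laws of $(\sigma^k\eps(x),\log(n\omega(I_k(x))))$. The sequences $\sigma^{k+L}\eps(x)$ and $\sigma^L\eps(\sigma^kx)$ agree at all indices greater than $-L$. By H\"older continuity,
\[
\log\omega(I_{k+L}(x))=-S_k\varphi(x)+\log\omega(I_L(\sigma^kx))+O(e^{-cL}).
\]
So, by \eqref{key}, for $\Phi\in C_c(\Sigma\times\R)$ all limit points of $\int\Phi\,d\Omega_n$ differ from
\[
\iint\Phi(\sigma^L\eps(x),s)H(x)\,d\omega(x)\,ds
\]
by an amount tending to zero as $L\to\infty$. It follows that the images of $H\omega$ under $x\mapsto\sigma^L\eps(x)$ converge to a shift-invariant measure $\Pi$, and that $\Omega_n\to\Pi\otimes ds$ vaguely.

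The condition $k=k_n(x)$ reads $0\le s<\rho(\sigma^k\eps(x))+o(1)$, and the boundary of $\cX$ is a null set. This proves the first assertion.

By \eqref{green}, the two halves of any piece have comparable $\omega$-measure. Hence the $\Pi$-measure of a cylinder decays exponentially with its length, and almost surely both digits occur infinitely often at negative indices. This gives the second assertion.
\end{proof}

For each $\eps$, only countably many $s$ are exceptional, so $\PP$-a.e.\ $\eta$ is not exceptional. For such $\eta$, let $v_\eta$ be the standard frame of $\cK_\eta$. It exists because $\cK_\eta(0,0)\ge c$, by Theorem \ref{bounds}.

Next we introduce translations. Let $\cN_\eta$ be the distribution function of $\omega_\eta$ with $\cN_\eta(0)=0$. Let $y_\eta(t)$ be the least solution of $\cN_\eta(y)=t$; it is the only solution for all but countably many $t$. Define $\Theta_t\eta\in\cX$ by moving the origin to $y_\eta(t)$, carrying $\omega_\eta$ along, and magnifying by the power of $3$ that brings the result into $\cX$. Apart from the convention at the endpoints of gaps, $\Theta_t$ is a flow.

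The same affine change of variable takes $\cK_\eta$ to a positive multiple of $\cK_{\Theta_t\eta}$. So, for a nonzero row vector $\alpha$, it takes the function $\alpha v_\eta$ to a function $\tilde\alpha v_{\Theta_t\eta}$. The map $\alpha\mapsto\tilde\alpha$ is real linear with positive determinant. This defines a skew product
\[
\widehat\Theta_t(\eta,\alpha)=(\Theta_t\eta,\tilde\alpha)\qquad\text{on }\cX\times\R P^1 .
\]

Define $\alpha_n(x)\in\R P^1$ by requiring that $p_n(x+3^{-k}z)$ be proportional to $\alpha_n(x)v(z)$. Here $k=k_n(x)$, and $v$ is the standard frame of the rescaled CD kernel. We claim that every limit law of $(\eta_n,\alpha_n)$ is invariant under $\widehat\Theta_t$.

To see this, fix $t\ne0$. Since $s$ has a density given $\eps$, for a.e.\ $\eta$ the solution $y_\eta(t)$ is unique and $\Theta_t\eta$ is interior to $\cX$. Let $x'$ solve $\cN(x')=\cN(x)+t/n$. If $(\eta_n,\alpha_n)(x)$ tends to $(\eta,\alpha)$, with such a non-exceptional $\eta$, then \eqref{conv} shows that $(\eta_n,\alpha_n)(x')$ tends to $\widehat\Theta_t(\eta,\alpha)$. The laws of $x$ and $x'$ differ by $O(1/n)$ in total variation, which proves the claim. In particular, $\Theta_t$ preserves $\PP$.

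The following lemma is the main step.

\begin{lemma}\label{unique}
There is exactly one probability measure on $\cX\times\R P^1$ that has marginal $\PP$ and is invariant under all $\widehat\Theta_t$. It is carried by the graph of a measurable function $\eta\mapsto\alpha(\eta)$.
\end{lemma}

\begin{proof}
Existence follows from the preceding paragraph. It suffices to show that every such measure has point masses as its conditional measures $\pi_\eta$, since we may apply this to the average of two of them. Suppose instead that $\pi_\eta$ is not a point mass on an invariant set of positive measure.

\emph{Step 1: an invariant pair of directions.} We use a standard reduction for projective cocycles (compare \cite{Zim}). To each probability measure $\pi$ on $\R P^1$ other than a point mass, we assign an unordered pair of distinct points of $\C P^1$, measurably and $SL_2(\R)$-equivariantly.

If all atoms of $\pi$ have mass less than $1/2$, take its conformal barycenter \cite{DE} and the complex conjugate point. If $\pi$ consists of two atoms of mass $1/2$, take these atoms. Otherwise exactly one atom has mass at least $1/2$; remove it and renormalize. If the new measure falls under one of the first two cases, take its pair. If not, pair its heaviest atom with the one removed.

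Applying this to $\pi_\eta$ gives pairs $\Gamma(\eta)$. By Fubini's theorem, for a.e.\ $\eta$ in our set and a.e.\ $t$, the skew product carries $\Gamma(\eta)$ to $\Gamma(\Theta_t\eta)$. By Lusin's theorem, there is a compact set $Y\subset\cX$ of non-exceptional environments, with $p=\PP(Y)>0$, on which $\Gamma$ is defined and both $\Gamma(\eta)$ and $\cK_\eta$ are continuous. Put
\[
Y_h=\{\eta\in Y:\eta^h\in Y\}.
\]
Then $\PP(Y_h)\to p$ as $h\downarrow0$.

\emph{Step 2: transfer matrices nearly preserve the pair.} Let $\eta\in Y_h$. Realize $\eta$ and $\eta^h$ as in \eqref{conv}, using the same $x,k$ and the degrees $n$ and $\lfloor e^hn\rfloor$. By Lemma \ref{normal}, the transfer matrices between the standard frames form a normal family. So there is $T\in\cT$ with $v_{\eta^h}=Tv_\eta$. Write $\Gamma(\eta)=\{\alpha_1,\alpha_2\}$ and $\Gamma(\eta^h)=\{\alpha_1',\alpha_2'\}$, and put
\begin{equation}\label{psi}
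\Psi(z)=\frac{\prod_{j,l=1}^2\det(\alpha_j'T(z),\alpha_l)}{\det(\alpha_1,\alpha_2)^2\det(\alpha_1',\alpha_2')^2}.
\end{equation}
This function does not depend on the row vectors chosen to represent the four points. It is also unchanged when either frame is changed by an element of $SL_2(\R)$.

We claim that
\begin{equation}\label{small}
\Psi(0)\to0\quad\text{as }h\downarrow0,
\end{equation}
uniformly in $\eta\in Y_h$ and in the choice of $T$. By compactness of $Y$ and Lemma \ref{normal}, we may consider a sequence along which $\eta$ and $\eta^h$ converge to the same point of $Y$, with frame $v$, and $T$ converges to some $T_0\in\cT$. Then $T_0v=v$.

Fix $z\in\C_+$. The Hermitian form $[T_0u]-[u]$ is nonnegative and vanishes at $u=v$. Hence $[T_0u-u,v]=0$ for all $u$, where $[\,\cdot,\cdot\,]$ is the sesquilinear form associated with $[\,\cdot\,]$. Since $T_0v=v$ and $\det T_0=1$, the vector $T_0u-u$ is a multiple of $v$. As $[v]>0$, we get $T_0=I$. The two pairs have the same limit, which consists of distinct points. So one factor in the numerator of \eqref{psi} tends to zero while the denominator does not. This proves \eqref{small}.

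If $\Theta_t\eta\in Y_h$, then $(\Theta_t\eta)^h=\Theta_{e^ht}(\eta^h)$. We may therefore apply \eqref{small} after moving the origin. For a.e.\ $\eta\in Y_h$, this gives
\begin{equation}\label{many}
|\Psi(y_\eta(t))|\le o(1)\quad\text{for a.e.\ $t$ with }\Theta_t\eta\in Y_h,
\end{equation}
where $o(1)$ depends only on $h$.

\emph{Step 3: choice of an environment.} Let $R=R(\eps,h)$ be defined by $M_\eps(iR)=1/h$. For each small $h$ we choose $\eta\in Y_h$ satisfying \eqref{many} and the following two conditions, with constants independent of $h$:
\begin{enumerate}
\item[(a)] The set $\{t:\Theta_t\eta\in Y_h\}$ has measure at least $p/(8h)$ in each of $[-1/h,0]$ and $[0,1/h]$.
\item[(b)] $\cK_{\eta^h}(iR,-iR)\le C\,\cK_\eta(iR,-iR)$.
\end{enumerate}

Consider the set of $\eta\in Y_h$ violating (a) on a given side. An orbit segment of length $1/h$ spends time at most $p/(8h)$ in this set. By invariance of $\PP$, the set has measure at most $p/8$.

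For (b), the function $\psi(s)=\log\cK_{(\eps,s)}(iR,-iR)$ is nondecreasing. On $[0,1+\max\rho]$ it is at least $-C$, by Theorem \ref{bounds} and \eqref{sand}, since $K_n(z,\bar z)$ is nondecreasing in $|\Im z|$. It is at most $C/h$, by \eqref{lim} and $R\le Ch^{-1/\gamma}$. Hence
\[
\int_0^{\rho(\eps)}\big(\psi(s+h)-\psi(s)\big)\,ds\le C .
\]
By Markov's inequality, (b) with a large constant fails on a set of measure at most $p/8$. So the choice is possible.

By \eqref{green}, $y_\eta$ maps at least one of the two intervals in (a) into $B(0,CR)$. Also, a subinterval of $B(0,CR)$ of length $\kappa R$ has $\omega_\eta$-measure at most $C\kappa^\gamma/h$. Thus, for each $m$, there is $\kappa_m>0$ such that $\Psi(Rz)$ is $o(1)$ at $m$ points of $[-C,C]$ with mutual distances at least $\kappa_m$.

\emph{Step 4: a triangular limit.} Let $\tilde v=(A,B)^{\mathsf T}$ and $\tilde v'=(A',B')^{\mathsf T}$ be the standard frames of $R\cK_\eta(Ra,Rb)$ and $R\cK_{\eta^h}(Ra,Rb)$; the primes do not denote derivatives. Let $\widetilde T(z)\in\cT$ be the matrix $T(Rz)$ written in these frames. Represent both pairs in these frames by unit row vectors, so that the denominator of \eqref{psi} has modulus at most one.

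By (b) and Lemma \ref{normal}, along a sequence $h\to0$ the four vectors converge, and $\widetilde T$ converges to some $T_\infty\in\cT$ of exponential type. By Step 3, the limit of the numerator of \eqref{psi} has infinitely many zeros in $[-C,C]$. So one of its four factors vanishes identically. That is, for some unit vectors $\alpha,\alpha'$,
\[
\alpha'T_\infty(z)=\lambda(z)\alpha .
\]
The function $\lambda$ is entire, has no zeros, and is of exponential type. Hence $\lambda(z)=e^{c_0+c_1z}$ with $c_0,c_1\in\C$. Since $T_\infty$ is real on $\R$, we may conjugate this identity if necessary, and so assume that $\alpha'(\zeta,1)^{\mathsf T}\ne0$ for $\zeta\in\C_+$.

\emph{Step 5: growth in the gaps.} Let $\Im z=1$, and put $\zeta=A(z)/B(z)$ and $\zeta'=A'(z)/B'(z)$. Both quotients map $\C_+$ into itself and fix $i$. By the Schwarz--Pick lemma, $\zeta$ and $\zeta'$ are within hyperbolic distance $C+C\log|z|$ of $i$. Moreover,
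\[
\widetilde T(z)\binom\zeta1=\frac{B'(z)}{B(z)}\binom{\zeta'}1,\qquad
\Big|\frac{B'(z)}{B(z)}\Big|^2=\frac{\Im\zeta}{\Im\zeta'}\,\frac{\cK_{\eta^h}(Rz,R\bar z)}{\cK_\eta(Rz,R\bar z)}.
\]
Therefore
\begin{equation}\label{grow}
\|\alpha'\widetilde T(z)\|^2\ge c|z|^{-C}\,\frac{\cK_{\eta^h}(Rz,R\bar z)}{\cK_\eta(Rz,R\bar z)},\qquad \Im z=1 .
\end{equation}
The ratio of kernels is at least one, so $|\lambda(z)|^2\ge c|z|^{-C}$ on the whole line $\Im z=1$. This forces $\Re c_1=0$. Thus $|\lambda|$ is constant on that line.

Now fix a large $\Lambda$. Let $a$ be the midpoint of the set $\cC_k(\eps)$ whose diameter lies in $(\Lambda R/3,\Lambda R]$. Then $|a|\le\Lambda R$ and $d=\dist(a,F_\eps)\ge\Lambda R/18$. Hence
\[
M_\eta(a+id)\ge cM_\eps(i\Lambda R)\ge c\Lambda^\gamma/h .
\]
Apply Lemma \ref{gap} with $n+\ell=\lfloor e^hn\rfloor$, and pass to the limit \eqref{conv}. At $z=a/R+i$, the ratio in \eqref{grow} is at least $\frac14e^{c\Lambda^\gamma}$. Letting $h\to0$, we find a point of the line $\Im z=1$ where
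\[
|\lambda|^2\ge c\Lambda^{-C}e^{c\Lambda^\gamma}.
\]
Since $\Lambda$ is arbitrary, this contradicts the constancy of $|\lambda|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cantor}]
By Lemma \ref{renew}, \eqref{conv} and the extended continuous mapping theorem, the rescaled kernels converge in distribution to $\cK_\eta$, where $\eta$ has law $\PP$. This proves (i).

By Lemma \ref{unique}, $(\eta_n,\alpha_n)$ converges in distribution to $(\eta,\alpha(\eta))$. So, jointly with $\eta_n$, a suitable multiple of $p_n(x+3^{-k}z)$ converges in distribution to the nonzero entire function $\alpha(\eta)v_\eta(z)$. By Hurwitz's theorem and \eqref{conv}, $\xi_n$ converges in distribution to
\[
\xi(\eta)=\sum_{y:\ \alpha(\eta)v_\eta(y)=0}\delta_{\cN_\eta(y)} .
\]
For each $t$, almost surely $\xi(\Theta_t\eta)$ is the translate of $\xi(\eta)$ by $-t$. Thus $\xi$ is stationary. If $n'/n\to1$, then $(\eta_n,\eta_{n'})$ converges in distribution to $(\eta,\eta)$, because the boundary of $\cX$ is null. Since $\xi$ is a function of $\eta$, this completes (ii). None of $\PP$, $\cK_\eta$ and $\alpha(\eta)$ involves $w$.

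Finally, suppose that $\xi(\eta)$ is almost surely a lattice $\ell\Z+\theta(\eta)$ with $\ell$ fixed. Then $f=e^{-2\pi i\theta/\ell}$ satisfies $f\circ\Theta_t=e^{2\pi it/\ell}f$. Let $U_h\eta$ be the representative of $\eta^h$ in $\cX$. The map $U_h$ preserves $\PP$, since $\Pi$ is shift-invariant, and $U_h\Theta_t=\Theta_{e^ht}U_h$. So $f\circ U_h$ is an eigenfunction of the flow with frequency $e^h/\ell$. As $h$ varies, these functions form an uncountable orthonormal set in the separable space $L^2(\PP)$, which is impossible.
\end{proof}

\end{document}
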